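\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{eg}{Example}
\newtheorem*{defn}{Definition}

\title{Finite groups which act on the five-disk have fixed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite group acting locally linearly on a disk of dimension at most four is
known to have a fixed point, while the icosahedral group acts smoothly without
one on every disk of dimension at least six. We settle the remaining dimension:
every locally linear action of a finite group on $D^5$ has a fixed point. The
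same is true on every compact contractible manifold of dimension at most five,
and hence for real algebraic actions on contractible varieties of these
dimensions.

The proof shares one step with McCooey's work on pseudofree actions on
$S^2\times S^2$. We delete part of the singular set and apply duality to what
is left.
\end{abstract}

\maketitle

\section{Introduction}

Every homeomorphism of a disk has a fixed point, and one of the oldest problems
about transformation groups is to decide when a finite group of homeomorphisms
has a common one. For groups of prime power order, Smith theory supplies it. In
general there need be none: Floyd and Richardson~\cite{FR} found an action of
the icosahedral group $A_5$ without fixed points on a disk of high dimension,
and Oliver~\cite{Oliver} determined which finite groups have such actions. This
leaves the question of which \emph{disks} carry them.

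Locally linear actions on $D^n$ have fixed points if $n\le 4$; see Buchdahl,
Kwasik and Schultz~\cite{BKS}. On the other hand, by work of Morimoto and of Bak
and Morimoto~\cite{BM}, $A_5$ acts smoothly on $S^n$ with exactly one fixed
point for each $n\ge 6$. Removing an invariant ball about that point gives an
action on $D^n$ with none. To our knowledge the case of $D^5$ has remained open,
even for smooth actions, and so has that of general compact contractible
manifolds of dimension four or five.

Homology cannot decide these cases. The action of $A_5$ on the Poincar\'e sphere
$SO(3)/A_5$ by left translation has a single fixed point. If $\Sigma_0$ is the
complement of an open invariant ball about it, then $\Sigma_0\times D^1$ and
$\Sigma_0\times D^2$ are compact \emph{acyclic} manifolds on which $A_5$ has no
fixed point. So the fundamental group has to enter. The same difficulty arises
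in the conjecture of Casacuberta and Dicks~\cite{CD} that a finite group acting
on a finite contractible $2$-complex has a fixed point. That conjecture was
proved by Sadofschi Costa~\cite{SC} for $A_5$, and by Piterman and Sadofschi
Costa~\cite{PSC} in general. Their theorem does not apply here, since our
manifolds are not given with equivariant $2$-dimensional spines.

Our main result, Theorem~\ref{main}, is that \emph{every locally linear action
of a finite group on a compact contractible manifold of dimension at most five
has a fixed point}. Six is therefore the least dimension of a disk with a smooth
fixed-point-free action of a finite group. More precisely, we show that any
fixed-point-free action on a compact acyclic manifold $M$ of dimension at most
five shares two features with the example above: a subgroup $A_5$ already has no
fixed point, and $\pi_1(M)$ has a nontrivial representation in $SO(3)$. We do
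not settle the corresponding problem for arbitrary actions on $\br^4$ and
$\br^5$ (for $\br^4$, see~\cite[Section 4]{Survey}), but we do settle it for
real algebraic actions.

One step of the proof parallels the way in which McCooey~\cite[Section 4]{McCooey},
following Edmonds~\cite{Spheres}, excludes groups from acting on
$S^2\times S^2$. He removes the singular set, divides by the group, and finds
that the boundary of the quotient violates Poincar\'e duality, in one case by a
count modulo two. We remove only a part of the singular set. Duality then gives
no contradiction, but it shows that the icosahedral representation of the
orbifold fundamental group of the remainder can be deformed along a curve. A
count modulo two takes place on this curve. Two other ideas are borrowed. Using
a degree argument for representations in $SO(3)$ to detect the fundamental group
of an acyclic $A_5$-space is the method of~\cite{SC}, and goes back to
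Gerstenhaber and Rothaus~\cite{GR}. Varying the angle around a singular stratum
is familiar from the theory of cone-manifolds~\cite{CHK}.

The paper is arranged as follows. Section~\ref{groups} contains the group
theory, including the count just mentioned. In Section~\ref{acyclic} we use
Smith theory, in the manner of~\cite{BKS} and~\cite{GMZ}, to reduce the problem
to $A_5$ and to find the dimensions of its fixed sets. In
Section~\ref{contractible} we choose the set to be removed, compute the homology
and fundamental group of its complement, and deduce the main theorem.

\section{Group theory}\label{groups}

\noindent{\bf Notation:} We write $D_k$ for the dihedral group of order $2k$, so
that $D_2\cong\bz_2\times\bz_2$. Fix an embedding of $A_5$ in $SO(3)$, and let
$V=\mathfrak{so}(3)\cong\br^3$ be the resulting $A_5$-module. A group equipped
with a homomorphism to $A_5$ acts on $V$ through that homomorphism.

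\smallskip

The maximal subgroups of $A_5$ are isomorphic to $A_4$, $D_3$ or $D_5$, and each
is its own normalizer. A subgroup of order three lies in exactly three larger
proper subgroups. These are its normalizer $D_3$, and two copies of $A_4$ which
are exchanged by the involutions of this $D_3$.

The irreducible real representations of $A_5$ have dimensions $1,3,3,4,5$. The
two of dimension three are distinguished by the trace of an element of order
five, and both are irreducible on $A_4$. The character table gives the
dimensions of the fixed subspaces in the faithful representations of dimension
five:
\begin{equation}\label{table}
\begin{array}{c|cccccc}
 &\bz_2&\bz_3&\bz_5&D_2&A_4&A_5\\ \hline
3+1+1&3&3&3&2&2&2\\
4+1&3&3&1&2&2&1\\
5&3&1&1&2&0&0
\end{array}
\end{equation}

We also need a standard fact about deformations (cf.~\cite[Section 1]{Goldman}).

\begin{lem}\label{smooth}
Let $\Gamma$ be finitely generated, and let $\rho_0:\Gamma\to A_5\subset SO(3)$
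be a homomorphism with $H^2(\Gamma;V)=0$. Then near $\rho_0$ the real algebraic
set $\Hom(\Gamma,SO(3))$ is a smooth manifold, whose tangent space at $\rho_0$
is the space of cocycles $Z^1(\Gamma;V)$.
\end{lem}

\begin{proof}
This set consists of the real points of an affine scheme of finite type, whose
tangent space at $\rho_0$ is $Z^1(\Gamma;V)$. Let $B$ be an Artin local
$\br$-algebra with residue field $\br$, and let $J$ be a proper ideal killed by
the maximal ideal. The obstruction to lifting a deformation
$\Gamma\to SO(3,B/J)$ of $\rho_0$ to $SO(3,B)$ lies in
$H^2(\Gamma;V)\otimes J=0$. So the scheme is smooth at $\rho_0$.
\end{proof}

The next proposition is the only place where more than homology is extracted
from a fundamental group.

\begin{prop}\label{parity}
Let $\Gamma$ be a finitely generated group, let $\rho_0:\Gamma\to A_5$ be a
surjection, and let $m\in\Gamma$ be an element whose image has order three. Let
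$\Pi$ be the quotient of $\Gamma$ by the normal closure of $m^3$, and let $\pi$
be the kernel of $\Pi\to A_5$. Suppose that
\begin{enumerate}
\item $\pi$ is perfect,
\item some subgroup $D\subset\Gamma$ maps isomorphically to a subgroup
$D_5\subset A_5$, and
\item $H^1(\Gamma;V)\ne0$ and $H^2(\Gamma;V)=0$.
\end{enumerate}
Then there is a nontrivial homomorphism $\pi\to SO(3)$.
\end{prop}

\begin{proof}
Assume there is none. Consider the compact real algebraic set
$$R=\{\rho\in\Hom(\Gamma,SO(3))\ :\ \rho|_D=\rho_0|_D\},$$
and the function $f(\rho)=\tr\rho(m)$ on it. The centralizer of $\rho_0(D)$ in
$SO(3)$ is $\{1,\kappa\}$, where $\kappa$ is the half-turn about the five-fold
axis. Conjugation by $\kappa$ is an algebraic involution $\tau$ of $R$ which
preserves $f$.

\smallskip\noindent{\bf Claim 1:} The zeros of $f$ are $\rho_0$ and
$\tau\rho_0$.

A rotation has trace zero exactly when it has order three. So $\rho_0$ and
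$\tau\rho_0$ are zeros, and any zero $\rho$ factors through $\Pi$. By
assumption it then factors through $A_5$. It agrees with $\rho_0$ on an element
of order five, so it is conjugate to $\rho_0$ in $O(3)$, and hence in $SO(3)$.
The conjugating element centralizes $\rho_0(D)$, so it is $1$ or $\kappa$.

\smallskip\noindent{\bf Claim 2:} Near each zero, $R$ is a smooth curve with $f$
as a local coordinate.

It is enough to consider $\rho_0$. We have $V^D=0$ and $H^1(D;V)=0$. So the
conjugacy class of $\rho_0|_D$ is a three-dimensional manifold which is open in
$\Hom(D,SO(3))$. Restriction to $D$ commutes with conjugation, so it is a
submersion at $\rho_0$ from the manifold of Lemma~\ref{smooth} to this conjugacy
class. Hence $R$ is a manifold near $\rho_0$, with tangent space
$$Z=\{z\in Z^1(\Gamma;V)\ :\ z|_D=0\}\cong H^1(\Gamma;V)\ne0.$$
It remains to show that $df$ is injective on $Z$.

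For $z\in Z$, the number $df(z)=\tr(z(m)\rho_0(m))$ is a nonzero constant times
the component of $z(m)$ along the axis of $\rho_0(m)$. If this vanishes, then
$$z(m^3)=(1+m+m^2)z(m)=0.$$
The restriction of $z$ to $\ker\rho_0$ is a $\Gamma$-equivariant homomorphism to
$V$. So $z$ vanishes on the normal closure of $m^3$, and descends to $\Pi$.
Since $\pi$ is perfect, $z$ descends further to $A_5$, where it is the
coboundary of some $v\in V$. Finally $z|_D=0$ gives $v\in V^D=0$, so $z=0$.

\smallskip\noindent{\bf Claim 3:} If $\tau\rho=\rho$, then $f(\rho)=-1$.

Such a $\rho$ has its image in the centralizer of $\kappa$, which is a copy of
$O(2)$. The composite $\epsilon:\Gamma\to O(2)/SO(2)=\bz_2$ is nontrivial,
because the involutions of $D$ reverse the axis of $\kappa$. But $\Pi$ is an
extension of one perfect group by another, so $\epsilon$ does not factor through
$\Pi$. Thus $\epsilon(m)$ is nontrivial. Every element of $O(2)\setminus SO(2)$
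is a half-turn in $SO(3)$, and has trace $-1$. This proves the claim.

\smallskip

By Claim 2, the point $\rho_0$ has a neighborhood $I$ in $R$ which is a
semialgebraic arc. Let $C\subset R$ be the Zariski closure of $I\cup\tau I$.
Taking the Zariski closure of a semialgebraic set does not change its
dimension~\cite[Section 2.8]{BCR}. So $C$ is a compact $\tau$-invariant real
algebraic curve, which coincides with $R$ near the two zeros of $f$. Such a
curve is a finite graph, and an even number of half-branches issue from each of
its points (\cite[Section 9.5]{BCR}; cf.~\cite[Lemma 3.3]{Milnor}).

Let $C_+=C\cap\{f\ge0\}$. By Claims 1 and 2, this is a finite graph whose only
vertices of odd valence are $\rho_0$ and $\tau\rho_0$. By Claim 3, $\tau$ acts
freely on it. So $C_+/\tau$ is a finite graph with exactly one vertex of odd
valence. This is impossible, since the valences in a finite graph add up to an
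even number.
\end{proof}

\begin{eg}
Condition 2 cannot be dropped. Remove the three-fold axes from the linear action
of $A_5$ on $D^3$. The orbifold fundamental group of the quotient is
$\Gamma=\langle a,b\mid a^2=b^5=1\rangle$. With $m=ab$ we have $\Pi=A_5$, and
conditions 1 and 3 hold. But $\Gamma$ contains no copy of $D_5$, because the
points fixed by $D_5$ have been removed along with the axes. In
Section~\ref{contractible}, the absence of a global fixed point is what lets us
keep them.
\end{eg}

\section{The acyclic case}\label{acyclic}

An action on a manifold is \emph{locally linear} if each point $x$ has a
neighborhood which is equivalent, as a $G_x$-space, to a representation, or (at
a boundary point) to the product of a representation with $[0,\infty)$. In the
second case we count the extra direction as a trivial summand of the local
representation. Smooth actions are locally linear.

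Throughout this section, $M$ is a compact $5$-manifold with the integral
homology of a point, and $G$ is a finite group acting effectively and locally
linearly on $M$. Then $M$ is orientable and $\partial M$ is a homology
$4$-sphere. We use the following standard facts (see~\cite{Bredon}) without
further comment.
\begin{enumerate}
\item Local representations are faithful, and so is the action on $\partial M$.
Each component of a fixed set $M^H$ is a compact, locally flat submanifold whose
boundary is its intersection with $\partial M$.
\item If $P$ is a $p$-group, then $M^P$ is orientable and $\bz_p$-acyclic. Being
compact, it is also $\bq$-acyclic. In particular it is connected, it is a disk
if its dimension is at most two, and its boundary is $S^2$ if its dimension is
three.
\item A self-map of a compact $\bq$-acyclic manifold has a fixed point.
\item An action of a finite group on $S^2$, or on a disk of dimension at most
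two, is conjugate to a linear one.
\end{enumerate}

\begin{defn}
A subgroup $H\subset G$ is \emph{large} if $M^H$ is a disk of dimension $0$, $1$
or $2$.
\end{defn}

If a normal subgroup $H$ is large, then $G$ acts on the disk $M^H$, and so has a
fixed point. We begin with two simple groups.

\begin{lem}\label{afive}
Suppose $G=A_5$. If $G$ has a fixed point, then $G$ is large. If it has none,
then $M^{A_4}$ is a $2$-disk and $\dim M^{\bz_3}=3$.
\end{lem}

\begin{proof}
The three involutions of $D_2$ are conjugate in $G$, so their fixed sets have
the same dimension. The three nontrivial characters of $D_2$ therefore occur
with equal multiplicity in the local representation at a point of $M^{D_2}$, and
this multiplicity must be one. Hence $\dim M^{\bz_2}=3$, and $M^{D_2}$ is a
$2$-disk. The group $A_4/D_2\cong\bz_3$ acts on this disk. At a point of
$M^{A_4}$ it permutes the three normal characters cyclically, so a subgroup
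$\bz_3\subset A_4$ fixes exactly a line in the normal space.

\smallskip\noindent{\bf Case 1:} $\bz_3$ rotates $M^{D_2}$ nontrivially.

Then $M^{A_4}$ is a single point $x$, and $M^{\bz_3}$ is an arc through $x$. An
involution $w$ in the normalizer $D_3$ of $\bz_3$ fixes some point of the arc.
There the normal representation to the arc consists of two copies of the
irreducible plane of $D_3$, on each of which $w$ is a reflection. As
$\dim M^w=3$, the involution $w$ acts trivially along the arc, and so fixes all
of it. Thus $x$ is fixed by $A_4$ and $D_3$, which generate $G$, and
$M^G=\{x\}$.

\smallskip\noindent{\bf Case 2:} $\bz_3$ acts trivially on $M^{D_2}$.

Then $M^{A_4}$ is a $2$-disk and $\dim M^{\bz_3}=3$. If $G$ fixes a point $x$,
the local representation at $x$ belongs to one of the first two rows
of~(\ref{table}). In the first row, the component of $M^G$ through $x$ has the
same dimension as the disk $M^{D_2}$ which contains it, so $M^G=M^{D_2}$. In the
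second row, for the same reason, $M^G$ is the arc $M^{\bz_5}$.
\end{proof}

\begin{lem}\label{asix}
Suppose $G=A_6$, and that every subgroup isomorphic to $A_5$ has a fixed point.
Then $M^G$ is a single point.
\end{lem}

\begin{proof}
At a fixed point of a Sylow subgroup $\bz_3\times\bz_3$, the local
representation is the sum of a trivial line and two planes with different
kernels. So two of the four subgroups of order three have three-dimensional
fixed sets, and the other two have one-dimensional fixed sets. Also, two of the
four are generated by $3$-cycles, and two by products of disjoint $3$-cycles.
Therefore one of the two conjugacy classes of subgroups of order three in $G$
has fixed sets of dimension three, and the other has fixed sets of dimension
one.

A subgroup $\bz_5$ lies in two copies of $A_5$, an intransitive one containing
$3$-cycles and a transitive one containing products of disjoint $3$-cycles.
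Together they generate $G$. Call them $A$ and $A'$, where the elements of order
three in $A'$ have one-dimensional fixed sets. By~(\ref{table}) and
Lemma~\ref{afive}, $M^{A'}$ is a point and $M^{\bz_5}$ is an arc. The local
representation of $A$ is then $4+1$, so $M^A=M^{\bz_5}\supset M^{A'}$. Hence
$M^G=M^{A'}$.
\end{proof}

To see that no other simple groups matter, we use a theorem of Mecchia and
Zimmermann (\cite[Lemma 4.3]{MZ1}; see also~\cite[Section 2]{MZ2}). It concerns
a finite group acting effectively, locally linearly and preserving orientation
on a homology $4$-sphere, and says that the maximal semisimple normal subgroup
is trivial, $A_5$, $A_6$, $SL(2,5)$, or a central product of two copies of
$SL(2,5)$. In particular, a nontrivial direct product of nonabelian simple
groups which acts in this way is $A_5$ or $A_6$.

\begin{prop}\label{reduction}
If every subgroup of $G$ isomorphic to $A_5$ has a fixed point, then $G$ has a
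fixed point.
\end{prop}

\begin{proof}
We argue by induction on $|G|$, for all $M$ at once. Let $G$ be nontrivial, and
let $L$ be a minimal normal subgroup. If $L$ is nonabelian, it is a direct
product of nonabelian simple groups, and it acts on $\partial M$ preserving
orientation. So it is $A_5$ or $A_6$, and it is large by Lemma~\ref{afive}
or~\ref{asix}. Otherwise $L$ is a $p$-group. Put $F=M^L$. If $\dim F\le2$, then
$L$ is again large. Two cases are left.

\smallskip\noindent{\bf Case 1:} $\dim F=4$.

Here $L$ is generated by a central involution $r$ which is locally a reflection.
Since $F$ is connected and $H_1(M;\bz_2)=0$, the hypersurface $F$ cuts $M$ into
two halves, which $r$ exchanges. Each half is a retract of $M$, hence acyclic,
and the Mayer--Vietoris sequence shows that $F$ is acyclic. We have
$G=G_0\times L$, where $G_0$ preserves the halves, and $G_0$ acts effectively on
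$F$.

If $A\subset G_0$ is isomorphic to $A_5$, then $M^A$ is a disk by
Lemma~\ref{afive}. The involution $r$ fixes a point of this disk, so $A$ fixes a
point of $F$. By induction, applied to $F\times[0,1]$, the group $G_0$ fixes a
point of $F$, and $G$ fixes the same point.

\smallskip\noindent{\bf Case 2:} $\dim F=3$.

Let $\overline G$ be the quotient of $G$ which acts effectively on $F$. Its
action on $\partial F=S^2$ embeds it in $O(3)$. Let
$\overline G^+=\overline G\cap SO(3)$.

If $\overline G^+$ is trivial, then $\overline G$ has order at most two, and has
a fixed point because $F$ is $\bq$-acyclic.

If $\overline G^+$ is nontrivial and is cyclic or dihedral, it contains a
nontrivial cyclic subgroup which is normal in $\overline G$. (For $D_2$, note
that $\overline G/\overline G^+$ has order at most two and permutes the three
subgroups of order two.) The fixed set of this cyclic subgroup in $F$ is a
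compact $1$-manifold with two boundary points. So exactly one of its components
is an arc. The arc is $G$-invariant, and contains a fixed point.

Suppose finally that $\overline G^+$ is $A_4$, $S_4$ or $A_5$. Then the
commutator subgroup of $\overline G\subset SO(3)\times\{\pm1\}$ is $D_2$, $A_4$
or $A_5$. Let $C$ consist of the elements of $G$ which fix $F$ pointwise and
preserve the orientation of $M$. This normal subgroup acts faithfully by
rotations on a normal plane to $F$, so it is cyclic. Its automorphism group is
abelian, so $G'=[G,G]$ centralizes it. Since $G'$ preserves the orientation of
$M$, we have a central extension
$$1\to G'\cap C\to G'\to[\overline G,\overline G]\to1.$$

If the quotient is $D_2$ or $A_4$, the preimage of $D_2$ in $G'$ is nilpotent
and is normal in $G$. Its Sylow $2$-subgroup $P$ is then normal in $G$. The
group $P$ preserves orientation and is not cyclic, so it does not embed in
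$SO(2)$, and $M^P$ has codimension at least three. Thus $P$ is large.

If the quotient is $A_5$, then $G''=[G',G']$ is a perfect central extension of
$A_5$, so it is $A_5$ or $SL(2,5)$. In the latter case its central involution
$t$ lies in $C$, and $\dim M^t\ge3$. But $t$ is also the involution in a
quaternion subgroup of order eight. That subgroup has a fixed point, and in any
faithful real representation of it the $(-1)$-eigenspace of $t$ has dimension at
least four. As $M^t$ is connected, this is a contradiction. So $G''\cong A_5$,
and $G''$ is a large normal subgroup by Lemma~\ref{afive}.
\end{proof}

\section{The contractible case}\label{contractible}

We keep the hypotheses on $M$ from Section~\ref{acyclic}. Until the end of the
proof of Proposition~\ref{icosahedral}, we also assume that $G=A_5$ and that
$M^G$ is empty. Our aim is to remove from $M$ an invariant set $T$ of
codimension two with the following properties:
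\begin{enumerate}
\item The points fixed by $D_5$ are not removed.
\item All the meridians of $T$ are equivalent under $G$.
\item The complement has no real homology in degree two.
\end{enumerate}
These will give the hypotheses of Proposition~\ref{parity}.

Fix an element $s$ of order three, and let $A$ and $A'$ be the two copies of
$A_4$ which contain it. Let $w$ be an involution normalizing $\langle s\rangle$,
so that $wAw^{-1}=A'$. By Lemma~\ref{afive}, $F=M^s$ is a compact, orientable,
$\bq$-acyclic $3$-manifold. It contains the properly embedded $2$-disks
$$\Delta=M^A\qquad\text{and}\qquad\Delta'=M^{A'}=w\Delta.$$
These are disjoint, since $A$ and $A'$ generate $G$. Each is two-sided, and
since $H^1(F;\bq)=0$, each cuts $F$ into two pieces.

\begin{defn}
Let $E$ be the closure of the component of $F\setminus\Delta$ which does not
contain $\Delta'$. Set
$$T_0=\bigcup_{g\in A}gE,\qquad T=\bigcup_{g\in G}gE,\qquad N=M\setminus T.$$
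\end{defn}

By the Mayer--Vietoris sequence, the compact $3$-manifold $E$ is $\bq$-acyclic.

\begin{lem}\label{shape}
The isotropy group is $A$ at points of $\Delta$, and $\langle s\rangle$ at
points of $E\setminus\Delta$. The set $T_0$ consists of four copies of $E$ glued
along $\Delta$, and $T$ is the disjoint union of five translates of $T_0$.
\end{lem}

\begin{proof}
The first assertion holds because $A$ is maximal and $M^G$ is empty. The set $E$
is connected, misses $\Delta'$, and contains $\Delta$. On the other hand, $wE$
is the closure of the component of $F\setminus\Delta'$ which does not contain
$\Delta$. Hence $E\cap wE=\emptyset$. So a point of $E\setminus\Delta$ is fixed
by none of $A$, $A'$ and $\langle s,w\rangle$, and its isotropy group is
$\langle s\rangle$.

Now suppose that $y$ and $gy$ both lie in $E$. Their isotropy groups are
conjugate by $g$. If $y\in\Delta$, it follows that $g$ normalizes $A$, so
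$g\in A$. If $y\notin\Delta$, then $g$ normalizes $\langle s\rangle$, and since
$E\cap wE=\emptyset$, we get $g\in\langle s\rangle$. This gives the stated
description of $T_0$ and $T$.
\end{proof}

Near an interior point of $\Delta$, the action of $A$ is the tetrahedral action
on $\br^3$ times the trivial action on $\br^2$. There $T$ is $Y\times\br^2$,
where $Y\subset\br^3$ is the union of the four rays through the vertices of a
tetrahedron. Near an interior point of $E\setminus\Delta$, the pair $(M,T)$ is
$(\br^5,\br^3)$. At points of $\partial M$ we have the corresponding half-space
models. By a \emph{meridian} we mean a small circle linking one of the
translates of $E\setminus\Delta$.

\begin{lem}\label{homology}
$H_2(N;\br)=0$, and $H_1(N;\br)\cong\Ind_A^G(V|_A)$ as a $G$-module.
\end{lem}

\begin{proof}
We use real coefficients. Write $T^\circ$ and $T_0^\circ$ for the parts of $T$
and $T_0$ in the interior of $M$. Write $\Delta^\circ$ and $E^\circ$ for the
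interiors of the manifolds $\Delta$ and $E$. Since $M$ is acyclic, duality gives
$$H_k(N)\cong H_{k+1}(M,N)\cong H_c^{4-k}(T^\circ)\qquad(k\ge1).$$
These isomorphisms are equivariant, because $G$ preserves orientation. By
Lemma~\ref{shape}, $H^*_c(T^\circ)$ is induced from the $A$-module
$H^*_c(T_0^\circ)$.

The set $T_0^\circ$ is the disjoint union of the closed subset
$\Delta^\circ\cong\br^2$ and four copies of $E^\circ$. Since $E$ is orientable
and $\bq$-acyclic, $H_c^*(E^\circ)$ is $\br$ in degree three and zero otherwise.
So there is an exact sequence
$$0\to H^2_c(T_0^\circ)\to H^2_c(\Delta^\circ)=\br
\stackrel{\delta}{\longrightarrow}\br^4\to H^3_c(T_0^\circ)\to0.$$
Orient $\Delta$, and orient each copy of $E$ so that it induces this orientation
on the part $\Delta$ of its boundary. Then $\delta$ is the diagonal inclusion.
The group $A$ fixes $\Delta$ pointwise, so it permutes the four oriented copies,
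and $\br^4$ is its usual permutation module. Hence $H^2_c(T_0^\circ)=0$, and
$H^3_c(T_0^\circ)$ is the irreducible three-dimensional representation of $A$,
which is $V|_A$.
\end{proof}

\begin{lem}\label{fundamental}
$N$ is connected and $\pi_1(N)$ is finitely generated. The map
$\pi_1(N)\to\pi_1(M)$ is onto, and its kernel is normally generated by
meridians.
\end{lem}

\begin{proof}
Call an open set $U\subset M$ \emph{standard} if it is a coordinate ball or
half-ball missing $T$, or if $(U,U\cap T)$ is homeomorphic to one of the local
models above. Standard sets form a basis for the topology of $M$. For each of
them, $U\setminus T$ is dense in $U$ and path connected, and its fundamental
group is generated by finitely many meridians. It follows that paths in $M$ can
be moved off $T$ by small homotopies. So $N$ is connected, and $\pi_1(N)$ maps
onto $\pi_1(M)$. Given a loop in $N$ and a null-homotopy of it in $M$, cut the
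homotopy into small squares and move their edges off $T$. This writes the loop
as a product of conjugates of loops in sets $U\setminus T$, and so identifies
the kernel.

By compactness, we can cover $M$ by finitely many standard sets $U_j$, so small
that whenever $U_j$ meets $U_k$, both lie in a standard set $U_{jk}$. Choose
points $v_j\in U_j\setminus T$. Any loop in $N$ based at $v_1$ is homotopic in
$N$ to a product of paths, each of which runs from some $v_j$ to some $v_k$
within $U_{jk}\setminus T$. For fixed $j$ and $k$, two such paths differ by an
element of the finitely generated group $\pi_1(U_{jk}\setminus T)$. Hence
$\pi_1(N)$ is finitely generated.
\end{proof}

\begin{prop}\label{icosahedral}
If $A_5$ acts locally linearly and without a fixed point on a compact acyclic
$5$-manifold $M$, then $\pi_1(M)$ has a nontrivial homomorphism to $SO(3)$.
\end{prop}

\begin{proof}
The action is effective, since $A_5$ is simple, so the preceding lemmas apply.
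Let $\Gamma$ be the group of all lifts of elements of $G$ to the universal cover
$\widetilde N$, and define $\Pi$ in the same way using $M$. There are exact
sequences
$$1\to\pi_1(N)\to\Gamma\stackrel{\rho_0}{\longrightarrow}G\to1,
\qquad 1\to\pi_1(M)\to\Pi\to G\to1.$$
By Lemma~\ref{fundamental}, $\Gamma$ is finitely generated, and $\Pi$ is its
quotient by the normal subgroup generated by the meridians.

Near an interior point of $E\setminus\Delta$, the element $s$ is a rotation
through one third of a turn about $E$. Lifting the path of rotations from the
identity to $s$, we obtain $m\in\Gamma$ such that $\rho_0(m)=s$ and $m^3$ is a
meridian. Since $E\setminus\Delta$ is connected and $G$ permutes its translates
transitively, every meridian is conjugate in $\Gamma$ to $m^3$ or $m^{-3}$. Thus
$\Pi$ is the quotient of $\Gamma$ by the normal closure of $m^3$. We check the
three conditions of Proposition~\ref{parity}, with $\pi=\pi_1(M)$.

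Condition 1 holds because $M$ is acyclic.

For condition 2, note that $M^{\bz_5}$ is compact and $\bq$-acyclic, so the
involution $D_5/\bz_5$ fixes a point $x$ of it. By Lemma~\ref{shape}, no point
of $T$ is fixed by an element of order five. Hence $x\in N$. The stabilizer in
$\Gamma$ of a point of $\widetilde N$ above $x$ maps isomorphically to
$G_x=D_5$.

For condition 3, since $G$ is finite we have
$$H^k(\Gamma;V)\cong\bigl(H^k(\pi_1(N);\br)\otimes V\bigr)^G.$$
The group $H^2(\pi_1(N);\br)$ injects into $H^2(N;\br)$, which is zero by
Lemma~\ref{homology}. So $H^2(\Gamma;V)=0$. The same lemma and Frobenius
reciprocity give
$$H^1(\Gamma;V)\cong\Hom_G(H_1(N;\br),V)\cong\Hom_A(V,V)\ne0.$$
Proposition~\ref{parity} now provides the required homomorphism.
\end{proof}

A manifold of dimension less than five can be multiplied by a disk on which the
group acts trivially. Propositions~\ref{reduction} and~\ref{icosahedral}
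therefore prove:

\begin{thm}\label{acyclictheorem}
Let a finite group $G$ act effectively, locally linearly, and without a fixed
point on a compact acyclic manifold $M$ of dimension at most five. Then some
subgroup of $G$ isomorphic to $A_5$ has no fixed point, and $\pi_1(M)$ has a
nontrivial homomorphism to $SO(3)$.
\end{thm}

For a contractible manifold the last conclusion is absurd. Dividing any given
group by the kernel of its action, we reach the main result.

\begin{thm}\label{main}
Every locally linear action of a finite group on a compact contractible manifold
of dimension at most five has a fixed point.
\end{thm}

Together with the examples of~\cite{BM}, this answers the question for disks.

\begin{cor}
Some finite group acts smoothly (or locally linearly) on $D^n$ without a fixed
point if and only if $n\ge6$.
\end{cor}

Dovermann and Masuda~\cite{DM} constructed fixed-point-free real algebraic
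actions of $A_5$ on varieties diffeomorphic to $\br^n$, for $n\ge6$. There are
none in lower dimensions.

\begin{cor}
Let $X\subset\br^q$ be a contractible nonsingular real algebraic set of
dimension at most five. Every finite group of algebraic automorphisms of $X$ has
a fixed point.
\end{cor}

\begin{proof}
The function $\varphi(x)=\sum_g|gx|^2$ on $X$ is invariant, proper, smooth and
semialgebraic, so it has only finitely many critical
values~\cite[Section 9.6]{BCR}. For large $c$, the set $\varphi^{-1}[0,c]$ is a
compact invariant smooth manifold and a deformation retract of $X$. Apply
Theorem~\ref{main} to it.
\end{proof}

The argument does not extend as it stands to arbitrary actions on $\br^4$ and
$\br^5$. Without compactness $\pi_1(N)$ need not be finitely generated, and then
there is no algebraic curve on which to count.

\end{document}
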